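\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}

\title{An Almost Polynomial-Time Construction of a Hitting Set\\
for Non-Oblivious Read-Once Branching Programs of Width 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\v{S}\'{\i}ma and \v{Z}\'{a}k gave a polynomial-size hitting set for read-once branching programs of width~3 that accept more than $5/6$ of their inputs, and asked about width~4. Their programs are non-oblivious: the order of the queries may depend on the input. For width~4, no explicit hitting set of size $n^{o(\log n)}$ has been published, even for programs that read the variables in the standard order. For every constant $\eps>0$ we construct an $\eps$-hitting set for non-oblivious programs of width~4 in time $n^{O((\log\log n)^2)}$. For general $\eps$ the seed length is $\widetilde O(\log n\cdot\log(1/\eps))$. The main step works for every constant width $w$. If a set fools, with inverse polynomial error, the programs of width $w-2$ that may reject at any level, then its Hamming neighborhood of constant radius hits the programs of width $w$. For non-oblivious programs of width~3 we obtain polynomial size for every constant $\eps$, and seed length $\widetilde O(\log(n/\eps))$ for all $\eps$.
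\end{abstract}

\section{Introduction}

A set $H\subseteq\{0,1\}^n$ is an \emph{$\eps$-hitting set} for a class of Boolean functions if it contains an accepted input of each member of the class that accepts at least $\eps2^n$ inputs. We call $\log|H|$ its \emph{seed length}. A multiset \emph{fools} a function with error $\delta$ if the average of the function over the multiset is within $\delta$ of its average over $\{0,1\}^n$. A pseudorandom generator enumerates such a multiset for a whole class, and so it also gives a hitting set.

Explicit constructions for \emph{read-once branching (1-branching) programs} are a central goal in the study of space-bounded randomness. A random set of polynomial size hits all such programs of polynomial size, while Nisan's generator~\cite{Nisan} has seed length $O(\log^2n)$. A recent preprint~\cite{OpenAI} proves $\mathrm{L}=\mathrm{BPL}$ by other means and leaves this gap open.

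Three versions of the model have been studied. A \emph{standard-order} program reads $x_1,\ldots,x_n$ in this order. An \emph{oblivious} program reads them in a fixed but unknown order. In a \emph{non-oblivious} program every node has its own variable. Nisan's generator is designed for the first version. Forbes and Kelley~\cite{FK} treated the second, and Chen, Lyu, Tal and Wu~\cite{CLTW} the third, with seed lengths of order at least $\log^2n$.

Shorter seeds are known for width~2~\cite{BDVY} and for constant-width programs that are regular, permutation or monotone~\cite{BRRY,CDG,DMRTV}. For width~3, \v{S}\'{\i}ma and \v{Z}\'{a}k~\cite{SZ} showed that an almost $O(\log n)$-wise independent set, enlarged by Hamming balls of radius~3, hits non-oblivious programs whenever $\eps>5/6$. Gopalan et al.~\cite{GMRTV} reached seed length $\widetilde O(\log(n/\eps))$ for all $\eps$ in the standard order. Meka, Reingold and Tal~\cite{MRT} constructed generators for oblivious programs of width~3 that are nearly optimal at constant error.

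For width~4, seed length $o(\log^2n)$ is listed as open even for hitting sets in the standard order~\cite{DH}; see also~\cite{CDG}. The closest result is conditional. Doron and Hoza~\cite{DH} reduce hitting standard-order programs of width~4 to fooling all programs of width~3 with inverse polynomial error, and they reduce that task to an open problem about permutation programs of width~6.

We give an unconditional construction for width~4 in the most general of the three models.

\begin{theorem}\label{main}
Let $0<\eps\le1/2$ and $\lambda=\lceil\log(2/\eps)\rceil$. There are $\eps$-hitting sets for non-oblivious 1-branching programs on $n$ variables whose size and construction time are bounded as follows.
\begin{enumerate}
\item[(i)] For width $4$, by $2^{O(\ell\log^2\ell)}$ where $\ell=\lambda\log^3(2\lambda)\log n$. For constant $\eps$ this is $n^{O((\log\log n)^2)}$.
\item[(ii)] For width $3$, by $n^{O(\lambda\log^2(2\lambda))}$. For constant $\eps$ this is polynomial.
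\item[(iii)] For width $3$, also by $2^{O(\ell\log^2\ell)}$ where $\ell=\log(n/\eps)$.
\end{enumerate}
\end{theorem}

The paper~\cite{SZ} closes by asking for a larger width and for $\eps\le1/n$. Parts (i) and (iii) answer these two questions in the model of~\cite{SZ}, up to factors polynomial in $\log\log n$ in the seed length. Part (ii) removes the threshold $5/6$. We do not reach polynomial size for width~4, and our result for larger widths is only a reduction.

As in~\cite{SZ}, the hitting set is a Hamming neighborhood of a \emph{rich} set. Our richness condition of order $k$ asks the set to fool \emph{$k$-tracks}, which are programs of width $k$ that may reject at any level. The main new result is that order $w-2$ suffices for width $w$. Thus width~4 calls for fooling only those width-3 programs in which one column is an absorbing rejecting state. This avoids the non-commutative permutation programs that stand in the way in~\cite{DH}.

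Reductions for the standard order cut the input into intervals and use a separate seed in each. That is impossible when the order is unknown. We instead start from a single rich string and repair its computation in a bounded number of places. The proof borrows the removal of the worst node of each level from~\cite{GMRTV}, and the division of a computation into stages of increasing acceptance probability from~\cite{HZ}. The rich set of order~2 is built with known techniques, which are credited in Section~\ref{sec:rich}.

Section~\ref{sec:def} defines programs, tracks and richness. Section~\ref{sec:nec} shows that a weak form of richness of order $w-2$ is necessary. Section~\ref{sec:suff} states that richness is sufficient and explains the proof, which continues through Sections~\ref{sec:single}--\ref{sec:rec}. Section~\ref{sec:rich} constructs a rich set of order~2, and Sections~\ref{sec:split}--\ref{sec:shrink} analyze it. Section~\ref{sec:concl} derives Theorem~\ref{main}.

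\section{Width-$w$ 1-branching programs and tracks}\label{sec:def}

Throughout, $n\ge2$ and logarithms are binary. A \emph{1-branching program} $P$ on $x_1,\ldots,x_n$ is a directed multigraph with nodes on levels $0,\ldots,d$. Level~0 consists of the \emph{source}. Level $d$ consists of \emph{sinks}, each accepting or rejecting. Every other node tests a variable and has two edges, labeled 0 and~1, into the next level. Nodes on the same level may test different variables. All nodes are reachable from the source, and no path tests a variable twice, so $d\le n$. Here a path tests the variables of all its nodes except the last. The \emph{width} is the largest size of a level.

An edge \emph{agrees} with an input if its label is the value of the variable tested at its tail. The \emph{computation} from a node follows the agreeing edges. We write $u\preceq v$ if there is a path from $u$ to $v$, possibly of length zero. The read-once property has three consequences that we use constantly.
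\begin{itemize}
\item A path that ends at $v$ and a path that starts at some $v'\succeq v$ test disjoint sets of variables.
\item On a uniform input, the computation from any node is a random walk that takes each outgoing edge with probability $1/2$.
\item If a path from the source to an accepting sink has at most $C$ edges that disagree with $\ba$, then $P$ accepts an input within Hamming distance $C$ of $\ba$.
\end{itemize}

A \emph{$k$-track} is defined like a 1-branching program of width at most $k$, except that it has a single sink, which accepts, and that edges may be missing. An input is rejected if its computation needs a missing edge. We identify a track with the event that it accepts and with the indicator of that event. The sure event and the empty event count as tracks. If two $k$-tracks test disjoint sets of variables, then their conjunction is a $k$-track, obtained by gluing the sink of one to the source of the other.

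For nodes $u,v$ of $P$ and a set $L$ of nodes, let $E[u,L,v]$ be the track formed by the paths from $u$ to $v$ whose interior nodes lie in $L$. If $L$ has at most $k$ nodes on each level, this is a $\max(k,1)$-track.

We write $\Pr$ and $\E$ for a uniform input, and $\Pr_A$ and $\E_A$ for a uniform member of a nonempty multiset $A\subseteq\{0,1\}^n$. We call $A$ \emph{$(k,\delta)$-rich} if
\[
\bigl|\Pr\nolimits_A[E]-\Pr[E]\bigr|\le\delta\qquad\text{for every $k$-track }E.
\]
Let $\Omega_C(A)$ be the set of strings within Hamming distance $C$ of a member of $A$. Its size is at most $(n+1)^C|A|$.

\section{A weak richness condition is necessary}\label{sec:nec}

A hitting set for width $w$ has to control polynomially rare events described by $(w-2)$-tracks, although it only hits programs of constant acceptance probability. The following elimination argument is in the spirit of~\cite{CH}. It explains our choice of richness condition and is not used later.

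\begin{proposition}\label{nec}
Let $w\ge3$ and $n=2m^2$. Divide the variables into $m$ blocks of size $m$ and $m^2$ spare variables. If $H$ is a $\frac12$-hitting set for width $w$, then there are a block and a nonempty $H'\subseteq H$ such that every $(w-2)$-track $E$ on this block with $\Pr[E]\le\frac1{2m}$ satisfies $\Pr_{H'}[E]\le\frac{\ln|H|}m$.
\end{proposition}

\begin{proof}
Suppose not, and put $\beta=(\ln|H|)/m$. Then $\beta<1$. Start with $H_0=H$. While $H_{i-1}$ is nonempty, choose a $(w-2)$-track $E_i$ on the $i$th block with $\Pr[E_i]\le\frac1{2m}$ that accepts more than a $\beta$ fraction of $H_{i-1}$. Let $H_i$ consist of the members of $H_{i-1}$ that $E_i$ rejects. Since $|H|(1-\beta)^m\le1$, some $H_j$ with $j\le m$ is empty.

The function $\neg E_1\wedge\dots\wedge\neg E_j$ accepts at least half of all inputs and no member of $H$. It is computed in width $w$ by running the tracks one after another with two extra columns. The first waits for the next track after the current track has rejected. The second is entered when a track accepts and leads to a rejecting sink. On each level the extra nodes test a new spare variable and ignore its value. This contradicts the choice of $H$.
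\end{proof}

\section{The richness condition is sufficient}\label{sec:suff}

\begin{theorem}\label{suff}
Fix $w\ge3$. Let $N=w(n+1)$, $0<\eps\le1/2$ and $\lambda=\lceil\log(2/\eps)\rceil$. There are integers $C=O_w(\lambda\log^{w-1}(2\lambda))$ and $C_0=O_w(1)$, independent of $n$, with the following properties.
\begin{enumerate}
\item[(i)] If $A$ is $(w-2,\,N^{-C-1})$-rich, then $\Omega_C(A)$ is an $\eps$-hitting set for 1-branching programs of width $w$.
\item[(ii)] If $A$ is $(w-1,\,\eps N^{-C_0-2})$-rich, then so is $\Omega_{C_0}(A)$.
\end{enumerate}
\end{theorem}

\subsection{The plan of the proof}

We follow the computation on a random $\ba\in A$ and allow ourselves to overrule $\ba$ a few times. Two columns of the program are removed, for different reasons.

The first is removed in Section~\ref{sec:column}. From some level on, every level has a node with high acceptance probability and a node with low acceptance probability. It is enough to reach a high node and then to avoid the low nodes. Each of these two tasks is a \emph{game} that involves only $w-1$ nodes per level.

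The second is removed inside a game. On each level we choose a node that the random walk visits with constant probability. These nodes form the \emph{spine}. An excursion away from the spine uses one node fewer per level, so it is described by a track and has almost the right probability under $A$. Richness tells us nothing about which spine nodes the computation on $\ba$ visits. We therefore launch an excursion from every spine node, visited or not.

If the game has a single target (Section~\ref{sec:single}), only a bounded expected number of these excursions are in danger of not returning to the spine. We repair each of them by induction on the width. If the game has many targets (Section~\ref{sec:many}), each of them may be very unlikely. A second moment argument then shows that many excursions come close to a target, and the single-target case steers the computation to the start of one of them. Section~\ref{sec:rec} completes the induction.

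\subsection{Games and near nodes}

Fix a program $P$ of width at most $w$ and a $(k,\delta)$-rich multiset $A$, where $k\ge1$. The program has at most $N$ nodes, and $N\ge9$.

For a node $v$ and a set $Z$ of nodes, let $\dist(v,Z)$ be the least number of edges that disagree with the input on a path from $v$ to $Z$. This is a function of the input, and
\[
\dist(v,Z)\le\dist(v,\{y\})+\dist(y,Z)
\]
for every node $y$. A \emph{context} for $(v,Z)$ is a $k$-track that tests none of the variables tested on paths from $v$ to $Z$. We say that $v$ is \emph{$(C,\eta)$-near} $Z$ if there is a path from $v$ to $Z$ and every context $E$ for $(v,Z)$ satisfies
\begin{equation}\label{near}
\Pr\nolimits_A\bigl[E\wedge\dist(v,Z)>C\bigr]\le\eta\Pr[E]+N^C\delta .
\end{equation}
The property is preserved when $C$ or $\eta$ increases. Every node of $Z$ is $(0,0)$-near $Z$.

Contexts let us use nearness in conjunction with a rare event elsewhere in the program. Let $E$ be a context for $(s,Z)$, and put
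\[
\pi=\Pr[E],\qquad \nu(g)=\E_A[E\cdot g]
\]
for a function or event $g$. Suppose that $s\preceq u\preceq y$, that $Z$ is reachable from $y$, and that $F$ is a $k$-track made of paths from $u$ to $y$. By the read-once property, $E\wedge F$ is a $k$-track of probability $\pi\Pr[F]$, and it is a context for both $(s,\{u\})$ and $(y,Z)$. More generally, let $F_1,\ldots,F_j$ be such tracks, where the end of each $F_i$ reaches the start of $F_{i+1}$. They test disjoint sets of variables, so
\begin{equation}\label{chain}
\Bigl|\nu(F_1\cdots F_j)-\pi\prod_i\Pr[F_i]\Bigr|\le\delta .
\end{equation}

A \emph{game} is a triple $(s,L,T)$, where $s$ is a node and $L,T$ are disjoint sets of \emph{live} nodes and \emph{targets}. A \emph{play} is a path from $s$ to $T$ whose interior nodes are live. The \emph{value} of the game is the probability that the random walk from $s$ begins with a play; it is 1 if $s\in T$. The \emph{width} of the game is the largest number of live nodes on a level.

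\begin{proposition}\label{game}
Let $0\le r\le k+1$, $0<\eps,\eta\le1$ and $\lambda=\lceil\log(2/\eps)\rceil$. There is an integer
\[
C_r(\eps,\eta)=O_r\bigl(\lambda\log^r(2\lambda/\eta)\bigr),
\]
depending only on $r,\eps,\eta$, with the following property. If a game $(s,L,T)$ has width at most $r$ and value at least $\eps$, and every target is $(C',\eta')$-near a set $Z$, then $s$ is $(C'+C_r(\eps,\eta),\,\eta'+\eta)$-near $Z$.
\end{proposition}

\subsection{Removing the first column}\label{sec:column}

We derive Theorem~\ref{suff} from Proposition~\ref{game}.

\begin{lemma}\label{top}
Let $k\ge w-2$, let $P$ accept with probability at least $\eps$, and let $Z$ be its set of accepting sinks. Then the source is $(C,\frac12)$-near $Z$, where $C=2C_{w-1}(\frac\eps2,\frac1{4w})+1$.
\end{lemma}

\begin{proof}
Let $q(v)$ be the acceptance probability of the random walk from $v$. Let $t_0$ be the last level on which all nodes have $q\ge\eps/2$. Level~0 has this property. If $t_0=d$, then $P$ accepts everything and there is nothing to prove.

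Otherwise every level after $t_0$ contains a node with $q<\eps/2$. It also contains a node with $q\ge\eps$, because the acceptance probability of $P$ is a weighted average of $q$ over the level. Let $T$ be the set of nodes after level $t_0$ with $q\ge\eps$, and note that $Z\subseteq T$. Put $D=C_{w-1}(\frac\eps2,\frac1{4w})$.

For $z\in T$, consider the game from $z$ with targets $Z$ in which the live nodes are the non-sinks after level $t_0$ with $q\ge\eps/2$. Its width is at most $w-1$. A walk that does not begin with a play meets a node with $q<\eps/2$, so the value is at least $q(z)-\eps/2\ge\eps/2$. Hence $z$ is $(D,\frac1{4w})$-near $Z$.

For $v$ on level $t_0$, consider the game from $v$ with targets $T$ in which all other nodes after level $t_0$ are live. Its width is at most $w-1$ and its value is at least $q(v)\ge\eps/2$. Hence $v$ is $(2D,\frac1{2w})$-near $Z$.

The computation from the source reaches one of the at most $w$ nodes of level $t_0$ with no disagreement. A context for the source is a context for each of these nodes. A union bound gives (\ref{near}) with right-hand side $\frac12\Pr[E]+wN^{2D}\delta$.
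\end{proof}

\begin{proof}[Proof of Theorem~\ref{suff}]
For (i), apply Lemma~\ref{top} with the sure event as context. A member of $A$ is farther than $C$ from the accepted inputs with probability at most $\frac12+\frac1N<1$.

For (ii), let $C_0$ be the integer of Lemma~\ref{top} for $\eps=1/w$. Merge the accepting sinks into one node $z$. On each level choose a node that the random walk from the source $s$ visits with probability at least $1/w$, and let $L$ consist of the nodes not chosen. Every accepting computation has a last chosen node. So there is a chosen node $u$ for which the $(w-1)$-track $F=E[u,L,z]$ has probability at least $\eps/(n+1)\ge3\eps/N$.

Apply Lemma~\ref{top} with $k=w-1$ to the program truncated at the level of $u$, with $u$ as its only accepting sink. The track $F$ is a context for $(s,\{u\})$. Thus, with $\delta=\eps N^{-C_0-2}$,
\[
\Pr\nolimits_A\bigl[F\wedge\dist(s,\{u\})\le C_0\bigr]\ge\tfrac12\Pr[F]-(N^{C_0}+1)\delta>0 .
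\]
Any string in this event is within distance $C_0$ of an accepted input.
\end{proof}

\section{Games with a single target}\label{sec:single}

In this section and the next, $1\le r\le k+1$ and Proposition~\ref{game} is assumed for $r-1$.

\begin{lemma}\label{single}
Let $0<\eta\le1$. If a game $(s,L,\{u\})$ has width at most $r$ and value at least $\frac1{8r}$, then $s$ is $(C,\eta)$-near $\{u\}$ with $C=O_r(\log^r(2/\eta))$.
\end{lemma}

\subsection{The spine and the critical nodes}

We may assume that $s\ne u$ and that every live node is an interior node of some play. Stop the random walk from $s$ when it enters a node outside $L$. Let $p(v)$ be the probability that it visits $v$, and let $q(v)$ be the value of the game $(v,L,\{u\})$.

On every level from that of $s$ to that of $u$, the products $p(v)q(v)$ over $v\in L\cup\{s,u\}$ add up to the value of the game. So we can choose on each of these levels one such node with
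\[
p(v)q(v)\ge\tau:=\frac1{8r^2}.
\]
The chosen nodes form the spine $S$, which contains $s$ and $u$. The set $L\setminus S$ has at most $r-1$ nodes on each level.

For $v\in L\cup\{s\}$, let $S_v$ be the set of spine nodes on levels after that of $v$. Let $\rho(v)$ be the value of the game $(v,L\setminus S,S_v)$. Since $u\in S_v$, we have $\rho(v)\ge q(v)$. The probability that $v$ is the last spine node on the walk is $p(v)(1-\rho(v))$ for $v\in S\setminus\{u\}$. These events are disjoint, so
\begin{equation}\label{risk}
\sum_{v\in S\setminus\{u\}}(1-\rho(v))\le\frac1\tau .
\end{equation}

Call $v$ \emph{critical} if $\rho(v)\le3/4$. If $v$ is not critical, then each successor of $v$ is either a spine node or a node of $L\setminus S$ with $\rho>1/2$. Hence the computation from a node $v\in S\setminus\{u\}$ stays in $L$ until it meets a critical node or a later spine node.

For a critical node $y$, let $E_{vy}$ be the event that $y$ is the first critical node on the computation from $v$ and that no spine node has been entered on the way, $y$ included. If $v$ is itself critical, then $E_{vv}$ is the sure event. Each $E_{vy}$ is a $k$-track. Call $(v,y)$ an \emph{alarm} if $E_{vy}$ is nonempty.

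In an alarm we have $\rho(y)\ge\tau$. Indeed, either $y=v$ and $\rho(y)\ge q(v)\ge\tau$, or $y$ is a successor of a non-critical node. Moreover, $1-\rho(v)\ge\frac14\sum_y\Pr[E_{vy}]$. By (\ref{risk}),
\[
M:=\sum_{(v,y)}\Pr[E_{vy}]\le\frac4\tau .
\]

\subsection{Repairing the computation}

Put $C_1=C_{r-1}(\tau,\eta\tau/8)$ and $J=\lceil\max(8e/\tau,\log(2/\eta))\rceil$. By Proposition~\ref{game} for $r-1$, the node $y$ of every alarm is $(C_1,\eta\tau/8)$-near $S_y$. Fix a context $E$ for $(s,\{u\})$ and define $\pi$ and $\nu$ as before. We consider two bad events.

The first is that $E_{vy}$ holds and $\dist(y,S_y)>C_1$ for some alarm $(v,y)$. All spine nodes reach $u$, so $E\wedge E_{vy}$ is a context for $(y,S_y)$. There are at most $N^2$ alarms. The $\nu$-measure of this event is therefore at most
\[
\frac{\eta\tau}8\,\pi M+N^{C_1+2}\delta\le\frac\eta2\,\pi+N^{C_1+2}\delta .
\]

The second is that $E_{v_1y_1},\ldots,E_{v_Jy_J}$ all hold for some alarms with $y_i\preceq v_{i+1}$ and with $v_1,\ldots,v_J$ on strictly increasing levels. By (\ref{chain}), its $\nu$-measure is at most
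\[
\pi\frac{M^J}{J!}+N^{2J}\delta\le\pi\Bigl(\frac{eM}J\Bigr)^J+N^{2J}\delta\le\frac\eta2\,\pi+N^{2J}\delta .
\]

Suppose that neither event occurs. Build a path from $s$ as follows. From a spine node $v\ne u$, follow the input until a later spine node is entered or a critical node $y$ outside $S_v$ is met. In the latter case $E_{vy}$ holds, and we continue from $y$ to $S_y$ along a path with at most $C_1$ disagreements. The process ends at $u$. It makes fewer than $J$ repairs, since otherwise the second bad event would occur. Hence $\dist(s,\{u\})\le JC_1$.

This proves (\ref{near}) with $C=J(C_1+3)$. As $J=O_r(\log(2/\eta))$ and $C_1=O_r(\log^{r-1}(2/\eta))$, Lemma~\ref{single} follows.\qed

\section{Games with many targets}\label{sec:many}

\begin{lemma}\label{many}
The conclusion of Proposition~\ref{game} holds for games of width at most $r$ and value at least $1/4$, with an integer $C^*(\eta)=O_r(\log^r(2/\eta))$ in place of $C_r(\eps,\eta)$.
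\end{lemma}

\subsection{The spine and the promising nodes}

We may assume that $s\notin T$ and that every live node is an interior node of some play. In particular, every live node reaches $Z$. We may also assume that $\eta'\le1$, since otherwise (\ref{near}) follows directly from richness. Put
\[
\tau=\frac1{8r},\qquad\alpha=\frac\eta7,\qquad\theta=\frac{\tau^2\alpha^3}{48}.
\]
As before, stop the random walk from $s$ when it enters a node outside $L$, and let $p(v)$ be the probability that it visits $v$.

Let $t^*$ be the last level such that the plays ending after level $t^*$ have total probability at least $1/8$. The level of $s$ has this property. On every level from that of $s$ to $t^*$, choose a node of $L\cup\{s\}$ with $p\ge\tau$. These nodes form the spine $S$. Now delete from $L$ all nodes after level $t^*$. The value of the game remains at least $1/8$, and $L\setminus S$ has at most $r-1$ nodes on each level.

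Let $\rho(v)$ be the value of the game $(v,L\setminus S,T)$. Classifying plays by their last spine node gives
\begin{equation}\label{gain}
\sum_{u\in S}\rho(u)\ge\sum_{u\in S}p(u)\rho(u)\ge\frac18 .
\end{equation}
Call a node of $L\cup T\cup\{s\}$ \emph{promising} if $\rho\ge\theta$. Proposition~\ref{game} for $r-1$ and Lemma~\ref{single} give integers $C_1,C_2=O_r(\log^r(2/\eta))$ such that
\begin{align}
&\text{every promising node is $(C'+C_1,\,\eta'+\alpha)$-near $Z$,}\label{prom}\\
&\text{$s$ is $(C_2,\alpha)$-near $\{u\}$ for every $u\in S$.}\label{steer}
\end{align}
We take $C^*(\eta)=C_1+C_2+6$. If a spine node is promising, the lemma follows from (\ref{prom}), (\ref{steer}) and a union bound. Assume from now on that no spine node is promising.

No walk visits two nodes that are incomparable under $\preceq$. So an antichain in $S$ has at most $1/\tau$ nodes. By Dilworth's theorem~\cite{Dilworth}, $S$ is a union of at most $1/\tau$ chains. By (\ref{gain}), one of these chains, say $S_0$, satisfies $\sum_{u\in S_0}\rho(u)\ge\tau/8$.

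Let $L_0$ be the set of nodes of $L\setminus S$ that are not promising. For $u\in S_0$ and a promising node $y$, put $E_{uy}=E[u,L_0,y]$. This is a $k$-track, and we consider only the pairs $(u,y)$ for which it is nonempty. In such a pair $y$ is a successor of a node with $\rho<\theta$, so $\rho(y)<2\theta$. Every play of $(u,L\setminus S,T)$ has a first promising node. Hence $\rho(u)\le2\theta\sum_y\Pr[E_{uy}]$, and
\begin{equation}\label{mass}
M:=\sum_{(u,y)}\Pr[E_{uy}]\ge\frac\tau{16\theta}=\frac3{\tau\alpha^3}.
\end{equation}
For each $u$ the events $E_{uy}$ are disjoint. Thus $Y_u=\sum_yE_{uy}$ takes values in $\{0,1\}$, and $M\le N$. Put $Y=\sum_{u\in S_0}Y_u$.

\subsection{The second moment}

Fix a context $E$ for $(s,Z)$ and define $\pi$ and $\nu$ as before. Different excursions may overlap in time, and in a non-oblivious program they may also test the same variables on different levels. The following argument handles both cases at once.

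Fix $u'\in S_0$. Call an edge an \emph{exit} if its tail is different from $u'$ and reaches $u'$, while its head does not reach $u'$. Let $u\in S_0$ precede $u'$, and let $e$ be an exit whose tail is $u$ or lies in $L\setminus S$. Let $F_{ue}$ be the event that the computation from $u$ stays in $L\setminus S$ until it traverses $e$. This is a $k$-track, and it tests variables only at proper ancestors of $u'$.

If $E_{uy}$ holds and $y\not\preceq u'$, then the computation from $u$ to $y$ traverses an exit. Consequently,
\begin{equation}\label{cover}
Y_u\le\sum_{y\preceq u'}E_{uy}+\sum_eF_{ue}.
\end{equation}
The random walk from $s$ traverses at most one exit. The probability that it traverses $e$, with $u$ the last spine node up to the tail of $e$, is $p(u)\Pr[F_{ue}]$. These events are disjoint, so
\begin{equation}\label{exits}
\sum_{u,e}\Pr[F_{ue}]\le\frac1\tau .
\end{equation}

Each track on the right of (\ref{cover}) tests only variables of nodes that lie between $s$ and $u'$, with $u'$ excluded. It therefore shares no variable with $E$ or with any $E_{u'y'}$, and richness applies to the conjunction of the three. Expand
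\[
Y^2=Y+2\sum_{u\prec u'}Y_uY_{u'}
\]
and use (\ref{cover}) and (\ref{exits}). There are at most $N^2$ pairs $(u,y)$ and at most $2N^2$ pairs $(u,e)$, so
\[
\nu(Y^2)\le\pi\Bigl(M+M^2+\frac{2M}\tau\Bigr)+(N^2+6N^4)\delta .
\]
We also have $\nu(Y)\ge\pi M-N^2\delta$ and $\nu(1)\le\pi+\delta$. Since $M\le N$ and $N\ge9$, it follows that
\[
\nu\bigl((Y-M)^2\bigr)\le\frac{3\pi M}\tau+N^5\delta .
\]
By (\ref{mass}) we have $\alpha M\ge1$, and Chebyshev's inequality gives
\begin{equation}\label{cheb}
\nu\bigl(Y\le(1-\alpha)M\bigr)\le\alpha\pi+N^5\delta .
\end{equation}

\subsection{Choosing an excursion}

Let $Y^-$ count the pairs $(u,y)$ for which $E_{uy}$ holds and at least one of the inequalities
\[
\dist(s,\{u\})\le C_2,\qquad\dist(y,Z)\le C'+C_1
\]
fails. The track $E\wedge E_{uy}$ is a context for both $(s,\{u\})$ and $(y,Z)$. By (\ref{prom}) and (\ref{steer}),
\[
\nu(Y^-)\le(\eta'+2\alpha)\pi M+\bigl(N^{C_2+2}+N^{C'+C_1+2}\bigr)\delta .
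\]
As $(1-\alpha)M\ge1$, Markov's inequality gives
\begin{equation}\label{markov}
\nu\bigl(Y^-\ge(1-\alpha)M\bigr)\le\frac{\eta'+2\alpha}{1-\alpha}\,\pi+\bigl(N^{C_2+2}+N^{C'+C_1+2}\bigr)\delta .
\end{equation}

Outside the events in (\ref{cheb}) and (\ref{markov}) we have $Y>Y^-$. Then some pair $(u,y)$ satisfies $E_{uy}$ and both inequalities. Going from $s$ to $u$, following the input to $y$, and continuing to $Z$ shows that $\dist(s,Z)\le C'+C_1+C_2$.

Since $\eta'\le1$, the coefficients of $\pi$ in (\ref{cheb}) and (\ref{markov}) add up to at most $\eta'+7\alpha=\eta'+\eta$. The coefficients of $\delta$ add up to at most $N^{C'+C^*(\eta)}$. This proves Lemma~\ref{many}.\qed

\section{The recursion}\label{sec:rec}

We prove Proposition~\ref{game} by induction on $r$. In a game of width 0 and positive value, either $s$ is a target or $s$ has an edge to a target $z$. In the latter case $\dist(s,Z)\le1+\dist(z,Z)$, and every context for $(s,Z)$ is a context for $(z,Z)$. So $C_0(\eps,\eta)=1$ works.

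Let $r\ge1$ and assume the proposition for $r-1$, so that Lemma~\ref{many} is available. Let $q(v)$ be the value of the game $(v,L,T)$, and put $\eta_0=\eta/\lambda$. We claim that for $j\ge1$, every node $v$ with $q(v)\ge2^{-j}$ is
\[
\bigl(C'+jC^*(\eta_0),\ \eta'+j\eta_0\bigr)\text{-near }Z .
\]
For $j=1$ this is Lemma~\ref{many}. Let $j\ge2$. We may assume that $q(v)<2^{1-j}$. Let $T'$ consist of $T$ and of the live nodes with $q\ge2^{1-j}$. The claim for $j-1$ applies to every node of $T'$.

Every play from $v$ has a first node $y$ in $T'$. Its predecessor has $q<2^{1-j}$, and one step at most doubles $q$, so $q(y)<2^{2-j}$. Therefore $q(v)$ is at most $2^{2-j}$ times the value of the game $(v,L\setminus T',T')$. That value is thus at least $1/4$, and Lemma~\ref{many} proves the claim for $j$.

Taking $v=s$ and $j=\lambda$ gives the proposition with
\[
C_r(\eps,\eta)=\lambda C^*(\eta/\lambda)=O_r\bigl(\lambda\log^r(2\lambda/\eta)\bigr).
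\]
The proof of Theorem~\ref{suff} is complete.\qed

\section{The richness of iterated restrictions}\label{sec:rich}

For $I\subseteq\{1,\ldots,n\}$ let $\chi_I(x)=(-1)^{\sum_{i\in I}x_i}$. Write $f=\sum_I\hat f(I)\chi_I$ and put
\[
\|f\|_\theta=\sum_I\theta^{|I|}|\hat f(I)|\qquad(0<\theta\le1).
\]
This norm is multiplicative on functions of disjoint sets of variables. A multiset is \emph{$\gamma$-biased} if it fools every $\chi_I$ with error $\gamma$. It then fools every $f$ with error $\gamma\|f\|_1$. Alon, Goldreich, H{\aa}stad and Peralta~\cite{AGHP} construct $\gamma$-biased multisets in time polynomial in $n/\gamma$.

A 1-track computes a conjunction of literals or a constant, so its norm $\|\cdot\|_1$ is at most~1. Hence \emph{every $\delta$-biased multiset is $(1,\delta)$-rich}. For order~2 we prove the following.

\begin{theorem}\label{rich}
Let $0<\delta\le1/2$. A $(2,\delta)$-rich multiset can be constructed in time $2^{O(\ell\log^2\ell)}$, where $\ell=\log(n/\delta)$.
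\end{theorem}

The construction uses the iterated mild restrictions of~\cite{GMRTV} in the form of Forbes and Kelley~\cite{FK}. The analysis of one restriction follows~\cite{FK} and its non-oblivious extension in~\cite{CLTW}. Bounding Fourier weight by means of random restrictions goes back, for constant-width programs, to work such as~\cite{CHRT}. Measuring progress by the number of colliding layers comes from~\cite{MRT,DMRTV}. We include all proofs, because we need small error and non-oblivious order together.

Fix an integer $\ell\ge\max(2,\log n)$ and put $\gamma=2^{-c\ell\log\ell}$ for a sufficiently large absolute constant $c$. Let $B$ be a $\gamma$-biased multiset. Two strings $\ba,\bb$ define a \emph{restriction} $\sigma$, which sets $x_i=a_i$ when $b_i=0$ and leaves $x_i$ free when $b_i=1$. We write $f_\sigma$ for the restricted function. A \emph{round} chooses $\ba$ and $\bb$ independently from $B$.

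Let $A_R$ be the multiset obtained by performing $R$ independent rounds, each on the variables that are still free, and then taking the remaining variables from one more independent member of $B$. We shall show that, for some $R=O(\log\ell)$, it fools all 2-tracks with error $O(2^{-\ell}\log\ell)$. Since $|A_R|=|B|^{2R+1}=2^{O(\ell\log^2\ell)}$, a choice of $\ell=O(\log(n/\delta))$ then proves Theorem~\ref{rich}.

From now on a track may also contain nodes that test no variable and have at most one outgoing edge, provided that its depth is at most $n$. This makes the class closed under restrictions.

The proof has three steps. The first round breaks a 2-track into independent factors, each of which is affine up to a few variables (Section~\ref{sec:split}). Every round nearly preserves the acceptance probability (Section~\ref{sec:round}). Further rounds fix almost all of the non-affine variables, after which small bias suffices (Section~\ref{sec:shrink}).

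\section{Splitting a track}\label{sec:split}

A set $K$ of variables is a \emph{key} of a Boolean function $g$ if every assignment to $K$ turns $g$ into the indicator of an affine subspace over $\mathbb F_2$, possibly empty. After a restriction, the free part of a key is a key of the restricted function. The union of keys of several functions is a key of their product.

\begin{lemma}\label{key}
Suppose that $g$ has a key of size at most $t$. Then
\begin{enumerate}
\item[(i)] $\|g\|_1\le2^t$;
\item[(ii)] either $g\equiv1$ or $\E g\le1-2^{-t-1}$;
\item[(iii)] $\|g\|_\theta\le1$ for $\theta=1/(2t+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the key has size exactly $t$. For an assignment $z$ to the key, let $1_z$ be its indicator. Write the resulting affine indicator as $\mu_z+h_z$, where $\mu_z$ is its mean. Then $g=\sum_z1_z(\mu_z+h_z)$. An affine indicator has $\|\cdot\|_1\le1$, which gives (i). A proper affine subspace has density at most $1/2$, which gives (ii).

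For (iii), note that $\|h_z\|_\theta\le\theta(1-\mu_z)$, that $\|1_z\|_\theta=2^{-t}(1+\theta)^t$, and that
\[
g-\E g=-\sum_z(1-\mu_z)(1_z-2^{-t})+\sum_z1_zh_z .
\]
As $2^{-t}\sum_z(1-\mu_z)=1-\E g$, we obtain
\[
\|g-\E g\|_\theta\le(1-\E g)\bigl((1+\theta)^{t+1}-1\bigr)\le1-\E g .\qedhere
\]
\end{proof}

\begin{lemma}\label{split}
Let $f$ be a 2-track and $j\ge1$. Let $\sigma$ be defined by two independent $\beta$-biased strings, where $\beta\ge0$. Except with probability $n((15/16)^j+4^j\beta)$, the track $f_\sigma$ is zero or is a concatenation of 2-tracks on disjoint sets of variables, each with a key of size at most $6j$.
\end{lemma}

\begin{proof}
Delete the nodes that lie on no path from the source to the sink. Then every variable is tested at no more than two nodes. Indeed, nodes that test the same variable are pairwise incomparable. If there were three of them, a descendant of the earliest, the middle one, and an ancestor of the latest would be three distinct nodes on one level.

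A \emph{step} is the transition from a level to the next. It involves at most two variables. Call a step \emph{singular} if, for some assignment to these variables, the agreeing edges enter at most one node.

Name the nodes of each level by elements of $\mathbb F_2$. A step that is not singular induces a bijection of $\mathbb F_2$ under every assignment. It thus has the form $y\mapsto y+b$, where $b$ is the successor of node~0. This $b$ depends on at most one variable, so it is an affine function of the input.

Say that $\sigma$ \emph{cuts} a singular step if it fixes the variables of the step to such an assignment. A uniform restriction does so with probability at least $1/16$. Each step shares variables with at most two other steps. So among any $3j$ consecutive singular steps we can choose $j$ with pairwise disjoint sets of variables.

The event that none of these $j$ steps is cut has probability at most $(15/16)^j$ under a uniform restriction. It depends on at most $4j$ bits of $(\ba,\bb)$, so its indicator has $\|\cdot\|_1\le4^j$ by Parseval's identity and the Cauchy--Schwarz inequality. A union bound shows that, except with the stated probability, every run of $3j$ consecutive singular steps contains a cut step.

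Assume this, and assume that $f_\sigma\not\equiv0$. All accepting computations of $f_\sigma$ pass through the unique node entered by each cut step. These nodes divide the track into parts, each with at most $3j$ singular steps. By the read-once property, the parts test disjoint sets of variables.

The free variables of the singular steps of a part form a key. Once they are fixed, each singular step is a fixed partial map on $\mathbb F_2$, that is, an affine map defined on an affine subset. The current node is then an affine function of the input, and the survival of each step is an affine condition.
\end{proof}

\section{A single round}\label{sec:round}

Put $h=8\ell$.

\begin{lemma}\label{growth}
There is $W=2^{O(\ell\log\ell)}$ such that $\sum_{|I|\le h}|\hat f(I)|\le W$ for every 2-track $f$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a uniform restriction, so that $\E_\sigma\widehat{f_\sigma}(I)=2^{-|I|}\hat f(I)$. Choose $j=O(\ell^2)$ with $n(15/16)^j\le(n+1)^{-h}$, and put $\theta=1/(12j+2)$.

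If $f_\sigma$ splits as in Lemma~\ref{split}, then $\|f_\sigma\|_\theta\le1$ by Lemma~\ref{key}(iii). Its coefficients of degree at most $h$ then have total absolute value at most $\theta^{-h}$. In any case this total is at most $(n+1)^h$. Averaging over $\sigma$ gives the lemma with $W=2^h(\theta^{-h}+1)$.
\end{proof}

\begin{lemma}\label{round}
If $f$ is a 2-track and $\sigma$ is one round, then $|\E_\sigma\E f_\sigma-\E f|\le2^{-\ell}$.
\end{lemma}

\begin{proof}
For a node $v$ that tests $x_i$, put $\chi_v=(-1)^{x_i}$. The edge of $v$ labeled $b$ agrees with the input exactly when $(1+(-1)^b\chi_v)/2$ equals~1. Write $f$ as the sum, over paths from the source to the sink, of the products of these indicators, and expand the products. Since a path tests distinct variables, the degree of a term is the number of characters chosen.

Grouping the terms of degree above $h$ by the node at which the $(h+1)$st character is chosen gives
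\[
f=f^{\le h}+\sum_vH_vG_v .
\]
Here $f^{\le h}$ is the part of $f$ of degree at most $h$, and $H_v$ is the part of degree exactly $h$ of the 2-track that accepts when $v$ is reached. Further, $G_v=\frac12\chi_v(f_{v,0}-f_{v,1})$, where $f_{v,b}$ is the function computed from the head of the edge labeled $b$, or zero if that edge is missing. The functions $H_v$ and $G_v$ depend on disjoint sets of variables, and $|G_v|\le1/2$.

The mean of $(\chi_I)_\sigma$ is $\chi_I(\ba)$ if $\bb$ vanishes on $I$, and is zero otherwise. So the nonconstant terms of $f^{\le h}$ contribute at most $\gamma W$ to the error. Also, $\bb$ vanishes on a given set of size $h$ with probability at most $2^{-h}+\gamma$. Treating the diagonal and off-diagonal terms separately, we get
\[
\E_\sigma\bigl(\E(H_v)_\sigma\bigr)^2\le(2^{-h}+\gamma)\sum_I\hat H_v(I)^2+\gamma W^2\le2^{1-h},
\]
where we used Parseval's identity, Lemma~\ref{growth} and the choice of $\gamma$.

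By disjointness, $|\E(H_vG_v)_\sigma|\le\frac12|\E(H_v)_\sigma|$. There are at most $2n$ nodes $v$. The total error is therefore at most $\gamma W+n2^{(1-h)/2}\le2^{-\ell}$.
\end{proof}

Let $e_R(f)=|\E_{A_R}f-\E f|$. Applying Lemma~\ref{round} to each of $j$ successive rounds gives
\begin{equation}\label{err}
e_{R+j}(f)\le j2^{-\ell}+\E_\sigma e_R(f_\sigma),
\end{equation}
where $\sigma$ is the composition of these rounds.

\section{Shrinking the keys}\label{sec:shrink}

A \emph{$(t,b)$-product} is a 2-track that is a concatenation of 2-tracks, called \emph{factors}, on disjoint sets of variables. Each factor is given a key among its own variables, and some factors are \emph{marked}. The keys of the marked factors have total size at most $b$. Every other key has size at most $t$.

Choose $i_0$ with $192\ell\le2^{i_0}<384\ell$. For $-1\le i\le i_0$, let $\Delta_i$ be the supremum of $e_{12(i+1)}(f)$ over all $(2^i,(i_0-i)\ell)$-products $f$.

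For $i=-1$ the unmarked keys are empty, so $f$ has a key of size at most $(i_0+1)\ell$. Lemma~\ref{key}(i) gives
\[
\Delta_{-1}\le\gamma2^{(i_0+1)\ell}\le2^{-\ell}.
\]

\begin{lemma}\label{shrink}
For $0\le i\le i_0$ we have $\Delta_i\le\Delta_{i-1}+(13+2^{12})2^{-\ell}$.
\end{lemma}

\begin{proof}
Let $t=2^i$, $b=(i_0-i)\ell$ and $m=2^{t+1}\ell$, and let $f$ be a $(t,b)$-product. Discard the factors that are identically~1.

If more than $m$ unmarked factors remain, let $F$ be the concatenation of $m$ of them. Then $0\le f\le F$, and Lemma~\ref{key}(ii) gives $\E F\le(1-2^{-t-1})^m\le2^{-\ell}$. Hence $e_R(f)\le e_R(F)+2^{-\ell}$ for every $R$. Otherwise let $F=f$. In both cases $F$ is a $(t,b)$-product with at most $m$ unmarked factors.

Perform twelve rounds, and mark each unmarked factor whose key still has more than $t/2$ free variables. Put $j=\lceil\ell/t\rceil$. If fewer than $j$ factors are newly marked, their keys have total size below $\ell$, and $F_\sigma$ is a $(t/2,b+\ell)$-product.

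Otherwise there are $j$ factors, and a subset of more than $t/2$ variables in the key of each, such that all these variables remain free. The number of choices for the factors and subsets is at most
\[
\binom mj2^{tj}\le\bigl(e2^{t+1}t\bigr)^j2^{tj}\le2^{5tj}.
\]
A given choice remains free in one round with probability at most $2^{-tj/2}+\gamma\le2^{1-tj/2}$, since $tj<385\ell$. The rounds are independent. So the probability of $j$ or more new marks is at most
\[
2^{5tj}\cdot2^{12-6tj}\le2^{12-\ell}.
\]
The lemma now follows from (\ref{err}).
\end{proof}

Finally, let $f$ be any 2-track and let $R=12(i_0+1)+1$. Apply Lemma~\ref{split} to the first round with $j=32\ell$. Except with probability $2^{-\ell}$, the restricted track is zero or is a $(2^{i_0},0)$-product. By (\ref{err}) and Lemma~\ref{shrink},
\[
e_R(f)\le2\cdot2^{-\ell}+\Delta_{i_0}=O(2^{-\ell}\log\ell).
\]
This proves Theorem~\ref{rich}.\qed

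\section{Conclusion}\label{sec:concl}

Theorem~\ref{main} now follows by combining Theorems~\ref{suff} and~\ref{rich}.

For part (i), take $w=4$ in Theorem~\ref{suff}(i). The radius is $C=O(\lambda\log^3(2\lambda))$. Theorem~\ref{rich} supplies a $(2,N^{-C-1})$-rich multiset in time $2^{O(\ell\log^2\ell)}$ with $\ell=O(C\log n)$. Passing to the Hamming neighborhood multiplies its size by at most $(n+1)^C$.

For part (ii), take $w=3$ in Theorem~\ref{suff}(i) and use an $N^{-C-1}$-biased multiset, which is rich of order~1. For part (iii), take $w=3$ in Theorem~\ref{suff}(ii) and use Theorem~\ref{rich} with $\delta=\eps N^{-C_0-2}$.

Thus non-oblivious read-once branching programs of width~4 have explicit hitting sets of almost polynomial size for every constant acceptance probability. Two problems remain.

The first is polynomial size for width~4. By Theorem~\ref{suff}, it would follow from a polynomial-size set that fools 2-tracks with inverse polynomial error. Such a set would in particular be an optimal generator for read-once CNF formulas at that error.

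The second is width~5 and beyond. Theorem~\ref{suff} holds for every constant width, and for width~5 it asks for a rich set of order~3. Proposition~\ref{nec} shows that some control of rare 3-track events cannot be avoided. A 3-track can compute a conjunction of many products over the non-commutative group $S_3$, and the affine description of Section~\ref{sec:split} does not apply to these.

\begin{thebibliography}{99}
\bibitem{AGHP} N. Alon, O. Goldreich, J. H{\aa}stad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms} 3(3), 1992.
\bibitem{BDVY} A. Bogdanov, Z. Dvir, E. Verbin, A. Yehudayoff. Pseudorandomness for width-2 branching programs. \emph{Theory of Computing} 9, 2013.
\bibitem{BRRY} M. Braverman, A. Rao, R. Raz, A. Yehudayoff. Pseudorandom generators for regular branching programs. \emph{SIAM Journal on Computing} 43(3), 2014.
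\bibitem{CHRT} E. Chattopadhyay, P. Hatami, O. Reingold, A. Tal. Improved pseudorandomness for unordered branching programs through local monotonicity. \emph{STOC}, 2018.
\bibitem{CLTW} L. Chen, X. Lyu, A. Tal, H. Wu. New PRGs for unbounded-width/adaptive-order read-once branching programs. \emph{ICALP}, 2023, article 39.
\bibitem{CH} K. Cheng, W. M. Hoza. Hitting sets give two-sided derandomization of small space. \emph{CCC}, 2020.
\bibitem{CDG} G. Cohen, D. Doron, N. Goldgraber. A forward--backward weight analysis of INW for permutation branching programs. arXiv:2607.18168, 2026.
\bibitem{Dilworth} R. P. Dilworth. A decomposition theorem for partially ordered sets. \emph{Annals of Mathematics} 51(1), 1950.
\bibitem{DH} D. Doron, W. M. Hoza. Implications of better PRGs for permutation branching programs. \emph{APPROX/RANDOM}, 2025, article 28.
\bibitem{DMRTV} D. Doron, R. Meka, O. Reingold, A. Tal, S. Vadhan. Pseudorandom generators for read-once monotone branching programs. \emph{APPROX/RANDOM}, 2021.
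\bibitem{FK} M. A. Forbes, Z. Kelley. Pseudorandom generators for read-once branching programs, in any order. \emph{FOCS}, 2018.
\bibitem{GMRTV} P. Gopalan, R. Meka, O. Reingold, L. Trevisan, S. Vadhan. Better pseudorandom generators from milder pseudorandom restrictions. \emph{FOCS}, 2012.
\bibitem{HZ} W. M. Hoza, D. Zuckerman. Simple optimal hitting sets for small-success RL. \emph{SIAM Journal on Computing} 49(4), 2020.
\bibitem{MRT} R. Meka, O. Reingold, A. Tal. Pseudorandom generators for width-3 branching programs. \emph{STOC}, 2019.
\bibitem{Nisan} N. Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica} 12(4), 1992.
\bibitem{OpenAI} OpenAI. Exact derandomization of logarithmic space: $\mathrm{L}=\mathrm{RL}=\mathrm{BPL}$. Preprint, 2026.
\bibitem{SZ} J. \v{S}\'{\i}ma, S. \v{Z}\'{a}k. A polynomial-time construction of a hitting set for read-once branching programs of width 3. \emph{Fundamenta Informaticae} 184(4), 2021. arXiv:2101.01151.
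\end{thebibliography}

\end{document}
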